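# The Lekili–Segal equivalence for nodal torus actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a torus act on a Liouville manifold so that the exact symplectic quotient has nodal singularities. Over $\mathbb F_2$, we construct a fully faithful $A_\infty$-functor from the equivariant wrapped Fukaya category to the wrapped Fukaya category of the regular locus of the quotient. For Weinstein actions it is an equivalence on twisted complexes.

## 1. Introduction

Let $(X,\lambda)$ be a Liouville manifold of finite type with Liouville field $Z$. Let a compact torus $T$ act on $X$ preserving $\lambda$, with moment map $\mu$ given by evaluating $\lambda$ on the generators. Put $M=\mu^{-1}(0)$, let $M^\circ\subset M$ be the free locus, and put $Y^\circ=M^\circ/T$.

We call the action **nodal** if, at every point of $M$:

- the stabiliser is a torus $(S^1)^I$;
- the nontrivial part of its isotropy representation is $(\mathbb C^2)^I$, with the $i$-th circle acting on the $i$-th factor with weights $(1,-1)$.

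In this case $Y^\circ$ has a natural Liouville completion $Y$ (§2.2).

A *brane* is a connected, properly embedded, graded Lagrangian on which $\lambda$ has a compactly supported primitive. Any exact cylindrical Lagrangian acquires such a primitive after an isotopy, which can be taken equivariant if the Lagrangian is invariant.

We assume that $X$ has a $T$-invariant grading, that is, an invariant trivialisation $\Theta$ of $K_X^{\otimes2}$. Any grading that admits an invariant brane is homotopic to an invariant one: the cocycle $g^*\Theta/\Theta$ then has a logarithm, which can be averaged. Coefficients are in $\mathbb F_2$.

### Previous results

For free actions, equivariant Floer theory was compared with Floer theory of the quotient in [Ca, LLL, SC], and for wrapped categories in [CHLL].

At nodal levels, Lekili and Segal conjectured that the equivariant wrapped category $\mathcal W_T(X)$ is equivalent to $\mathcal W(Y)$. Their Conjecture A concerns algebraic torus fibrations, and their Conjecture B concerns circle actions [LS]. McBreen–Shende–Zhou proved a microlocal reduction theorem for multiplicative hypertoric varieties [MSZ]. Lee–Li–Liu–Mak computed the quotient side for hyperplane arrangements [LLLM].

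The best general result I know is that of Choa–Hu–Lau–Li [CHLL, §7]. They consider a nodal circle action, or an iterated conic fibration, and one invariant Lagrangian of "disk type" near the fixed locus. They obtain an isomorphism of *filtered vector spaces* between its equivariant Floer cohomology and the wrapped Floer cohomology of its quotient. Their result does not cover pairs of Lagrangians, products, functoriality or generation.

### New results

**Theorem A.** *Suppose the action is nodal.*

1. *There is a cohomologically fully faithful $A_\infty$-functor $\Psi:\mathcal W_T(X)\to\mathcal W(Y)$. It sends each invariant brane $L$ to a completion $\ell$ of $(L\cap M^\circ)/T$.*
2. *If $X$ is $T$-Weinstein (§6), the image of $\Psi$ generates. Hence $\operatorname{Tw}\mathcal W_T(X)\simeq\operatorname{Tw}\mathcal W(Y)$.*

No condition is imposed on $L$ near the singular locus, and no bulk deformation is needed. For compact $L$ we obtain a ring isomorphism $HW^*(\ell,\ell)\cong H_T^*(L)$.

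**Corollary B.** *Let $B$ be a smooth complex affine variety with a grading. Let $f_i\in H^0(B,\mathcal L_i^{\otimes2})$, $1\le i\le m$, cut out smooth divisors whose union $D$ has simple normal crossings. Let $T=(S^1)^m$ act in the standard way on*
$$X=\{x_iy_i=f_i\}\subset\operatorname{Tot}\Big(\bigoplus_i\mathcal L_i^{\oplus2}\Big).$$
*Then $\operatorname{Tw}\mathcal W_T(X)\simeq\operatorname{Tw}\mathcal W(B\setminus D)$, with gradings induced from $B$.*

The statement of [CHLL] in which one wraps only around the singular locus also extends to arbitrary pairs.

**Theorem C.** *Suppose the action is nodal, and let $L,K$ be invariant branes, disjoint at infinity, with completions $\ell,k$. Let $\ell^\nu$ be the sequence defined in §5. It wraps $\ell$ more and more around the singular locus, and by a small total amount elsewhere at infinity. Then*
$$\varinjlim_\nu HF^*(\ell^\nu,k)\cong HF_T^*(L,K).$$
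*If $L$ is a small positive pushoff of $K$, the limit is $H_T^*(K)$.*

**Scope.** As in [CHLL], we work in characteristic two, and $\mathcal W_T(X)$ is built from embedded exact invariant Lagrangians by the Borel construction (§4.1). In this setting the spectral parameter $-1$ of [LS] equals $1$. Theorem A is then Conjecture B for Weinstein actions, and Corollary B is Conjecture A for the displayed fibrations. I do not treat signs or other spectral components.

### Method

The singular moment correspondence has a smooth exact closure $\Gamma\subset X^-\times Y$, locally modelled on the Harvey–Lawson smoothing of the cone over a two-torus [HL]. It defines a functor by the cyclic-element method of Fukaya [Fu]. We implement this with the free end and energy argument of Lekili–Lipyanskiy [LL].

We then construct compatible wrappings of $X$ and $Y$ for which all generators outside the free locus have degrees tending to $+\infty$. This gives full faithfulness without counting any curve through the singular locus. The idea of using Hamiltonians of growing slope around the fixed locus comes from [CHLL].

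We take as known exact Floer theory for polygons and quilted strips [Se, WW, MWW], the analysis at a cleanly intersecting end [LL, §2], and the formalism of continuation elements and localisation [GPS1, §3]. Our convention is $\iota_{X_h}\omega=-dh$, so $\lambda(X_h)=Zh$. The flow of $h$ is $\psi_h^t$, and Floer groups are wrapped in the first argument.

## 2. The quotient and the correspondence

### 2.1. Blowing up the quotient

By the Marle–Guillemin–Sternberg normal form, each orbit in $M$ has a *chart*. This identifies an invariant neighbourhood of the orbit with a neighbourhood of $T'\times0$ in
$$T^*T'\times V\times(\mathbb C^2)^I,\qquad T\cong T'\times(S^1)^I,$$
where $V$ is a symplectic vector space. Write $\zeta$ for the cotangent coordinate and $v,x_i,y_i$ for the other normal coordinates. Then $M=\{\zeta=0,\ |x_i|=|y_i|\}$.

Let $F_1,\dots,F_s$ be the codimension-four components of the fixed sets of circle subgroups. In a chart they are the sets $\{x_i=y_i=0\}$. There are finitely many, since each is $Z$-invariant and so meets the compact skeleton, which lies in $M$.

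On $Y^\circ$ we have coordinates
$$v,\qquad p_i=\tfrac12|x_iy_i|,\qquad\theta_i=\arg(x_iy_i),$$
in which the reduced form is $\omega_V+\sum dp_i\wedge d\theta_i$.

**Lemma 2.1.** *Allowing $p_i=0$ defines a manifold with corners $Y_+$, with interior $Y^\circ$ and a proper map to $M/T$. Invariant smooth functions descend to smooth functions on $Y_+$, and $\lambda$ descends to a smooth Liouville form $\lambda_+$. The space*
$$\Gamma=M\times_{M/T}Y_+\subset X\times Y_+$$
*is a smooth manifold without boundary, on which the pullbacks of $\lambda$ and $\lambda_+$ agree.*

*Proof.* By Schwarz's theorem [Sch], an invariant smooth function in a chart is a smooth function of $\zeta,v,|x_i|^2,|y_i|^2,x_iy_i$. It is therefore smooth in $(v,p,\theta)$.

Apply this to the functions $v'$ and $x_i'y_i'$ of a second chart. On $M$, both $|x_i'y_i'|$ and $p_i$ are comparable to $\operatorname{dist}(\cdot,F_i)^2$. Hence $x_i'y_i'=p_iw$ near $F_i$, with $w$ smooth and nowhere zero. So $p_i'=p_i|w|/2$ and $\theta_i'=\arg w$ are smooth, and the charts are compatible.

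In a chart, $\lambda=\lambda_{\rm std}+dh$ with $h$ invariant. Thus $\lambda_+$ is the sum of a form on $V$, the form $\sum p_id\theta_i$, and $dh$. Finally, $\Gamma$ is parametrised by $T'$ and $(v,x_i,\theta_i)$ through
$$y_i=e^{\mathrm i\theta_i}\bar x_i,\qquad p_i=\tfrac12|x_i|^2. \tag{1}$$
The two forms agree on the dense subset $M^\circ\subset\Gamma$. ∎

Write $\Sigma_i=\{p_i=0\}$ for the faces of $Y_+$ and $\Sigma_I^\circ$ for its open strata. The local formulas give three facts.

- The characteristic line of $\Sigma_i$ is spanned by $\partial_{\theta_i}$, and $\lambda_+(\partial_{\theta_i})=0$ on $\Sigma_i$.
- Over $\Sigma_I^\circ$, the differential of $\Gamma\to Y_+$ has image $T\Sigma_I^\circ$.
- The complement of $M^\circ$ in $\Gamma$ has codimension two.

### 2.2. The Liouville manifold $Y$

Let $X_0$ be an invariant Liouville domain with completion $X$, and let $W\subset Y_+$ be the part lying over $X_0$. Call a one-form $\eta$ on $W$ *angular* if on each $\Sigma_i$
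$$\eta(\partial_{\theta_i})>0,\qquad(\iota_{\partial_{\theta_i}}d\eta)|_{T\Sigma_i}=0 .$$
Angular forms make up a convex set, which is nonempty by the next proof.

For small $\epsilon>0$, the form $\lambda_+-\epsilon\eta$ is Liouville. It has the same oriented characteristic lines on the faces $\Sigma_i$ and is negative on them. Its Liouville field therefore points outwards along every face of $W$.

Define **$Y$ to be the completion of $(W,\lambda_+-\epsilon\eta)$.** Changing $\eta$, $\epsilon$ or $X_0$ changes this domain by a Liouville homotopy. So does an invariant Liouville homotopy $\lambda+dh_\sigma$ on $X_0$. In §7 we check that $Y$ is the usual divisor complement in the affine case.

### 2.3. A model containing $Y_+$

**Proposition 2.2.** *After an invariant Liouville homotopy of $X$, we can realise $Y$ so that it contains $(Y_+,\lambda_+)$ as a closed subset, with $Y^\circ\hookrightarrow Y$ a homotopy equivalence. Moreover, for some $\delta>0$, each of $X$ and $Y$ carries:*

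- *a proper function $r>0$ with $Zr=r$ on $\{r\ge1\}$;*
- *functions $p_i$ with $Zp_i=p_i$, defined on open sets $\{p_i<\delta r\}$, such that $\{p_i\le\delta r/2\}$ is closed.*

*These functions have the following properties.*

1. *They Poisson commute, are $T$-invariant on $X$, and take the same values on the two sides of $\Gamma$.*
2. *The flow $R_i$ of $p_i$ is $4\pi$-periodic. On $X$ it rotates the normal bundle of $F_i$ by $e^{\mathrm it/2}$.*
3. *The **bad set** $\bigcup_i\{p_i\le0\}$ is $\bigcup_iF_i$ in $X$, and is $Y\setminus Y^\circ$ in $Y$.*

*Proof.* We work near $X_0$. Compare the compatible neighbourhoods of [Mc].

*Commuting rotations.* Suppose $R_1,\dots,R_{i-1}$ have been constructed. Call a tensor *symmetric* if, for each such $j$, it is $R_j$-invariant near $F_j$. Any tensor can be made symmetric by applying in turn the operators
$$u\longmapsto\rho(p_j/\delta)\operatorname{av}_{R_j}u+(1-\rho(p_j/\delta))u,$$
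where $\rho$ is a cutoff equal to $1$ near $0$.

Choose a $T$-invariant symmetric compatible metric. Apply the symplectic neighbourhood theorem to $F_i$, using the exponential map, the induced unitary normal connection, and Moser's argument with the radial homotopy. This construction commutes with local isometric symplectomorphisms preserving $F_i$. The earlier $R_j$ preserve $F_i$, because they commute with $T$. Hence the function $p_i=\frac14|\cdot|^2$ on the normal bundle is $T$-invariant and commutes with the earlier $p_j$, after shrinking $\delta$.

*Symmetrising $\lambda$.* We have $\operatorname{av}_{R_i}\lambda-\lambda=dh_i$, where
$$h_i=\frac1{4\pi}\int_0^{4\pi}\!\!\int_0^t(Zp_i-p_i)\circ R_i^\sigma\,d\sigma\,dt .$$
Since $Z$ is tangent to $F_i$, we have $h_i=O(p_i)$. Adding $d(\rho(p_i/\delta)h_i)$ therefore changes $\lambda$ by $O(\sqrt\delta)$ in $C^0$, and keeps $Z$ transverse to $\partial X_0$. Doing this for each $i$ makes $\lambda$ symmetric, so $Zp_i=p_i$. In the same way, a $C^1$-small change makes a defining function of $X_0$ symmetric.

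Take charts that are equivariant for the $R_i$ as well as for $T$. In them $p_i$ descends to the coordinate $p_i$ on $Y_+$, and $R_i$ descends to translation in $\theta_i$.

*Extending across the faces.* Choose a symmetric vector field $\xi$ near $\Sigma_1$, tangent to the outer face of $W$, with $\xi p_j=\delta_{1j}$ near $\Sigma_j$. It gives a collar compatible with all the $p_j$ and $R_j$. Prolong this collar to slightly negative $p_1$, and repeat for the other faces.

Extend $\lambda_+$ smoothly and symmetrise it. Redefine $p_i$ to be $\lambda_+(\partial_{\theta_i})$, which changes nothing on $W$. Then $p_i$ generates $R_i$ and $Zp_i=p_i$. So $W_\epsilon=\{p_i\ge-\epsilon\text{ for all }i\}$ is a Liouville domain with corners.

Identify $W$ with $W_\epsilon$ by the flow of a symmetric vector field that is tangent to the outer face and decreases each $p_i$ at unit speed near $\Sigma_i$. The form pulls back to $\lambda_+-\epsilon\eta_\epsilon$. Here $\eta_\epsilon$ is symmetric, converges smoothly as $\epsilon\to0$, and satisfies $\eta_\epsilon(\partial_{\theta_i})=1$ on $\Sigma_i$. It is therefore angular, and the completion of $W_\epsilon$ is $Y$.

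Round the corners of $W_\epsilon$ symmetrically, away from $W$. Complete $X_0$ and $W_\epsilon$, and extend the $p_i$ homogeneously. The two radial coordinates are symmetric and agree along $\Gamma$. Let $r$ be obtained from them by the same modification, making them a positive constant near the skeleta. ∎

Thus $\Gamma\subset X^-\times Y$ is a properly embedded Lagrangian on which the Liouville form vanishes. The grading of $X$ reduces to $Y^\circ$ and extends to $Y$. The resulting grading of $M^\circ\subset\Gamma$ extends to $\Gamma$, since the complement has codimension two.

### 2.4. Branes

Call a brane $\ell\subset Y$ **admissible** if it is transverse to all strata of $Y_+$, and $\ell\cap Y_+$ is nonempty, connected, and injects into $M/T$.

For such $\ell$, the fibre product $\Gamma\times_Y\ell$ is cut out transversally. It embeds in $X$ as an invariant brane $L=\Gamma\circ\ell$, and $L\times\ell$ meets $\Gamma$ cleanly in a copy of $L$. Admissibility persists under $C^1$-small compactly supported Hamiltonian perturbations. From now on $L,K$ denote the compositions of $\Gamma$ with $\ell,k$.

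**Lemma 2.3.** *Every invariant brane $L$ is $\Gamma\circ\ell$ for an admissible $\ell$ diffeomorphic to $(L\cap M^\circ)/T$.*

*Proof.* The primitive $f$ of $\lambda|_L$ is invariant, since its derivative along each generator is constant and $T$ is compact. Hence $L\subset M$.

In a chart centred on an orbit in $L$, the tangent space of $L$ splits by weights. Its part in the $i$-th copy of $\mathbb C^2$ is an invariant Lagrangian plane. After rotating $y_i$, this plane is $\{y_i=\bar x_i\}$. Identify $\mathbb C^2$ with $T^*\mathbb R^2$ by
$$x=(q+\mathrm i\xi)/\sqrt2,\qquad y=(\bar q+\mathrm i\bar\xi)/\sqrt2,\qquad q,\xi\in\mathbb C=\mathbb R^2 .$$
Then $L$ is locally the graph of the differential of an invariant function $G(q_V,(|q_i|^2)_{i\in I})$. With $G_i=\partial G/\partial|q_i|^2$, we find on $L$
$$p_i=\tfrac14|q_i|^2(1+4G_i^2),\qquad\theta_i=2\arctan(2G_i).$$
So the closure $\bar L\subset Y_+$ of $(L\cap M^\circ)/T$ is a smooth Lagrangian with corners. It is transverse to the strata and maps bijectively to $L/T$. It remains to extend it into $Y\setminus Y_+$.

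Choose a large $c$ with $f=0$ on $\{r\ge c-1\}$, and work near the compact set $Y_+\cap\{r\le c+1\}$. Extend $\bar L$ across the faces to a smooth submanifold $\ell'$, and extend $f$ to $\ell'$.

Each orbit of $(R_i)_{i\in I}$ in $\Sigma_I^\circ$ meets $\bar L$ at most once. By transversality to the stratum, it has no tangent direction in common with $\bar L$. So a small invariant neighbourhood of the orbit either misses $\ell'$, or has an invariant retraction onto $\ell'$ preserving the $p_i$. These retractions and a symmetric partition of unity extend functions and forms on $\ell'$ symmetrically.

Apply this to $\lambda|_{\ell'}-df$. Its extension $\beta$ vanishes on $Y_+$, and $\ell'$ is Lagrangian for $\omega-d\beta$. Moser's isotopy for $\omega-\sigma\,d\beta$ fixes $Y_+$. We may therefore assume that $\ell'$ is Lagrangian with primitive $f$. Now extend $f$ in the same way to a symmetric function $\tilde f$ vanishing on $Y_+\cap\{r\ge c-\frac12\}$.

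Let $Z'$ be the Liouville field of $\lambda-d\tilde f$. It is tangent to $\ell'$ and satisfies $Z'p_i=p_i$ near $\Sigma_i$. For small $\epsilon$, both $Z$ and $Z'$ point out of $W'=\{r\le c,\ p_i\ge-\epsilon\}$, whose corners we round.

Let $\varrho$ be the radial coordinate of $W'$ for $Z$. Let $\chi(\varrho)$ be a cutoff equal to $1$ on $W'$ and supported close to it. The Liouville field $Z''$ of $\lambda-d(\chi\tilde f)$ satisfies
$$Z''\varrho=(1-\chi)Z\varrho+\chi Z'\varrho>0\quad\text{on }\{\varrho\ge1\}.$$
It equals $Z$ at infinity and on $Y_+\cap\{r\ge c\}$. The forward $Z''$-orbit $\ell$ of $\ell'\cap W'$ is therefore a properly embedded Lagrangian with primitive $\chi\tilde f$, and $\ell\cap Y_+=\bar L$. It is $\bar L$ with an open collar attached, so it inherits the grading of $L$. ∎

## 3. The index estimate

For graded Lagrangian subspaces, not necessarily transverse, let $\deg(\Lambda,\Lambda')$ be the Floer degree of $(e^{\mathrm i\epsilon}\Lambda,\Lambda')$ for small $\epsilon>0$. Let $\vartheta$ be the real lift of $\frac1{2\pi}\arg\Theta$, with $\Theta$ and the almost complex structure chosen cylindrical at infinity. We use three standard facts.

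- **(D1)** $\deg(\Lambda,\Lambda)=0$, and pairs near $(\Lambda,\Lambda')$ have degree at least $\deg(\Lambda,\Lambda')$.
- **(D2)** $\deg$ is additive under direct sums. It is therefore unchanged by reduction along a subspace of $\Lambda\cap\Lambda'$.
- **(D3)** $\deg(\Lambda,\Lambda')$ differs from $\vartheta(\Lambda')-\vartheta(\Lambda)$ by at most $\dim\Lambda$.

Fix a smooth $g:\mathbb R\to[0,\infty)$ with $g'\le0$, with $g'=-1$ on $(-\infty,0]$, and with $g=0$ on $[1,\infty)$. For $0<\epsilon<\delta/2$ define, on both $X$ and $Y$,
$$H_\epsilon=\epsilon r\Big(1+\sum_i g\big(p_i/\epsilon r\big)\Big).$$
These functions are positive, are homogeneous at infinity, and Poisson commute. They agree on the two sides of $\Gamma$, so the product flow preserves $\Gamma$. Their flows therefore preserve admissibility and commute with $\ell\mapsto\Gamma\circ\ell$.

**Lemma 3.1.** *There is $\epsilon_0>0$ with the following property. For branes $A,A'$, both in $X$ or both in $Y$, there is a constant $c_{A,A'}$ such that*
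$$\deg_z(\psi_H^1A,A')\ge\tfrac14\sum_j\tau_j-c_{A,A'}$$
*for every finite sum $H=\sum\tau_jH_{\epsilon_j}$ with $\tau_j\ge0$ and $\epsilon_j\le\epsilon_0$, and every intersection point $z$ in the bad set.*

*Proof.* Regard $H$ as a function of $r$ and the $p_i$, and put $a_0=\partial H/\partial r$, $a_i=\partial H/\partial p_i$. Since $g(q)-qg'(q)$ is bounded,
$$|a_0|\le c_1\sum\tau_j\epsilon_j,\qquad a_i\le0,\qquad a_i=-\sum\tau_j\ \text{ on }\{p_i\le0\}. \tag{2}$$

The functions $r,p_i$ commute. So $\psi_H^t$ moves a point by the $r$-flow for time $ta_0$ and by each $R_i$ for time $ta_i$. Its differential is the differential of this composition with the times frozen, precomposed with the symplectic map $1+tS$, where
$$S=X_r\otimes da_0+\sum X_{p_i}\otimes da_i .$$
We bound the change of phase caused by each factor.

*The map $1+tS$.* A complex determinant of $(1+tS)e_1,\dots,(1+tS)e_n$, for a Lagrangian frame $e$, is a polynomial in $t$ of degree at most $n$ with no real zero. The phase changes by at most $n$.

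*The $r$-flow.* It is cylindrical at infinity, so it changes the phase by at most $c_2|a_0|$.

*The rotation $R_i$.* A full period $4\pi$ changes the phase by a locally constant integer. On $X$ this integer is $4$, as one sees along $F_i$. By reduction it is also $4$ on $Y$. So time $a_i$ changes the phase by $a_i/\pi+O(1)$, uniformly on $\{p_i\le\delta r/2\}$.

The bad set is preserved by the flow. On it, (2) bounds the total change of phase above by
$$(c_1c_2\epsilon_0-1/\pi)\sum\tau_j+O(1).$$
Choose $\epsilon_0$ with $c_1c_2\epsilon_0\le1/\pi-1/4$. The phases of $A$ and $A'$ are bounded, so (D3) completes the proof. ∎

## 4. Floer theory

### 4.1. The equivariant category

Write $T=(S^1)^m$. As in [Ca, CHLL], put
$$E_N=(S^{2N+1})^m,\qquad X_N=(X\times T^*E_N)/\!/T,\qquad L_N=L\times_TE_N .$$
Then $X_N$ is a graded Liouville manifold and $L_N$ is a brane in it. We use the ordinary Floer complexes of these branes, as in [Ca]; the paper [CHLL] uses a Morse model in the base direction.

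Fix a countable set of invariant branes and a positive invariant Hamiltonian $H$, homogeneous at infinity. For generic $\tau>0$, the branes $L^i=\psi_H^{i\tau}L$ and $K^j=\psi_H^{j\tau}K$ are disjoint at infinity whenever $i\ne j$. Let $\mathcal B_N$ be the directed Fukaya category with morphism complexes $CF^*(L^i_N,K^j_N)$ for $i>j\ge0$, together with strict units.

To take the limit in $N$, fix a nonprincipal ultrafilter on $\mathbb N$ and let $\mathcal B$ be the degreewise ultraproduct of the $\mathcal B_N$. A morphism of degree $d$ is thus a sequence of morphisms of degree $d$, and two sequences are identified if they agree on a set in the ultrafilter.

This operation commutes with cohomology. It returns the stable value of any sequence of finite-dimensional $\mathbb F_2$-spaces that stabilises, because a finite set equals its ultrapower. In particular it agrees with the inverse limit for any strict tower that stabilises in each degree, which is the kind of limit used in [CHLL]. We use it only to avoid constructing restriction functors.

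Write $HF_T^*(L,K)$ for the degreewise ultraproduct of the groups $HF^*(L_N,K_N)$. The proof of Theorem C shows that these groups do stabilise in each degree.

Let $\mathcal C$ be the set of continuation elements $L^{i+1}\to L^i$, and define
$$\mathcal W_T(X)=\mathcal B[\mathcal C^{-1}].$$
The usual invariance arguments [GPS1, §3], applied for each $N$, give independence of the wrapping and Floer data, and invariance under equivariant Liouville homotopy. We use the model of Proposition 2.2 and $H=H_{\epsilon_0}$.

### 4.2. The bimodule

Put $\Gamma_N=\Gamma\times_TE_N\subset X_N^-\times Y$. It is a properly embedded Lagrangian on which the Liouville form vanishes. For admissible $\ell$, the composition $\Gamma_N\circ\ell=L_N$ is transverse and embedded. We grade $\Gamma_N$, as we did $\Gamma$, so that this is an equality of graded branes. We give $\Gamma_N$ the primitive zero, and pull back the primitive of $L_N$ from $\ell$.

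Consider a countable poset of admissible branes in which $\ell>k$ implies that $\ell\cap k$ and $L\cap K$ are compact. Let $\mathcal A$ and $\mathcal B_N$ be the corresponding directed categories in $Y$ and $X_N$. Define
$$\mathcal Q_N(\ell,k)=\begin{cases}CF^*(L_N,\Gamma_N,k)&\ell>k,\\ \mathbb F_2\,e_\ell&\ell=k,\\ 0&\text{otherwise,}\end{cases}$$
with $e_\ell$ in degree zero. If the Hamiltonian perturbation is made in $X_N$, the generators of the first complex are those of $CF^*(L_N,K_N)$, with the same degrees and actions [WW].

The $(\mathcal B_N,\mathcal A)$-bimodule operations count quilted strips [MWW]. These have one patch in $X_N$, one patch in $Y$, seam condition $\Gamma_N$, and punctures on the two outer boundaries. When the input is $e_\ell$, the incoming end is **free**: it carries no Hamiltonian term, and converges to an arbitrary point of the clean intersection $(L_N\times\ell)\cap\Gamma_N$. This is the Y-end of [LL].

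Hamiltonian terms are compactly supported on each patch. For transversality we also allow non-split perturbations of the folded strip, supported away from its boundary and in a compact subset of $X_N\times Y$. Exactness excludes bubbles. Two further points need checking.

*Solutions stay in a compact set.* Choose a radial function $r$ on $X_N$ that restricts to the given $r$ on $M\times_TE_N$. On both patches use almost complex structures with $dr\circ J=-\lambda$ at infinity.

For a solution $u$ and a large generic $c$, let $S$ be the part of the unfolded domain where $r\circ u\ge c$. There $u$ is holomorphic and $\lambda$ vanishes on the boundary branes. Along the seam, the two values of $r$ agree and so do the two pullbacks of $\lambda$. The seam terms in Stokes' formula therefore cancel. A free end contributes nothing, by exponential decay. Hence
$$0\le\int_Su^*\omega=\int_{\{r\circ u=c\}}u^*\lambda\le0,$$
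where the last inequality follows from $dr\circ J=-\lambda$ as in [AS, Lemma 7.2]. So $u$ is locally constant on $S$, and $r\circ u\le c$.

*No strip breaks off at a free end.* Such a strip would be holomorphic with boundary on $L_N\times\ell$ and $\Gamma_N$. The action vanishes on their whole intersection, so its energy would be zero.

The remaining ends of the one-dimensional moduli spaces are the usual ones. They give the bimodule equations, with $e_\ell$ closed. Multiplication by $e_k$ and by $e_\ell$ gives chain maps
$$\alpha:\mathcal B_N(L,K)\to\mathcal Q_N(\ell,k),\qquad\beta:\mathcal A(\ell,k)\to\mathcal Q_N(\ell,k).$$
By the usual continuation argument, the induced maps on cohomology do not depend on the Floer data. They are also unaffected by compactly supported Hamiltonian isotopies of $L_N$ in the case of $\alpha$, and of $k$ in the case of $\beta$.

### 4.3. The comparison

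**Proposition 4.1.** *Let $\ell>k$.*

1. *The map $\alpha$ is a quasi-isomorphism.*
2. *Suppose $\deg\ge d$ at all points of $\ell\cap k$ and of $L\cap K$ that lie in the bad sets. Then for all large $N$, the map $\beta$ is an isomorphism on cohomology in degrees at most $d-2$.*

*Proof.* We arrange the data so that both maps are triangular for the action filtration.

For (1), perturb $L_N$ to be transverse to $K_N$ and use no Hamiltonian terms. The energy of a solution is the action of its output minus the action of its input. Thus a solution that does not increase action is constant, and there is exactly one for each generator.

For (2), perturb $k$ slightly to be transverse to $\ell$. The hypothesis persists, by (D1) and because the bad sets are closed. Now $L_N\cap K_N$ is the disjoint union of:

- one clean copy $E_y$ of $E_N$ for each $y\in\ell\cap k\cap Y^\circ$, along which $\deg=|y|$ by (D2);
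- a compact set lying over $\bigcup F_i$, along which $\deg\ge d$.

Choose a compactly supported $h\ge0$ on $X_N$ whose restriction to each $E_y$ is Morse. We require that this restriction has a single minimum $z_y$, with $h(z_y)=0$, and that its other critical points have index at least $2N+1$. Perturb by a small multiple of $h$, chosen generic near the second set.

The generators near $E_y$ correspond to the critical points of $h|_{E_y}$, and have degree $|y|$ plus the Morse index [Po]. All other generators have degree at least $d$, by (D1). So for large $N$, the map $y\mapsto z_y$ is a bijection between the generators of degree less than $d$ in the two complexes. It preserves degree and action.

In defining $\beta$, turn on the Hamiltonian monotonically towards the output. Since $h\ge0$, the energy is at most the action of the output minus that of the input. So for $y\in Y^\circ$, the only solution with input $y$ that does not increase action is the constant one at $(z_y,y)$.

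*The constant solutions are regular.* In both cases the linearised energy inequality shows that the kernel is zero. It remains to see that the index is zero.

Fold the strip. Let $\Lambda_0=T\Gamma_N$. Let $\Lambda_1$ and $\Lambda_2$ be the tangent spaces of the outer boundary condition next to the free end and next to the output, respectively.

- In (1), $\Lambda_1=TK_N\oplus Tk$ and $\Lambda_2=TL_N\oplus Tk$. The space $\Lambda_1\cap\Lambda_0$ is the graph of a map $TK_N\to Tk$, and $\Lambda_0\cap\Lambda_2=0$.
- In (2), $\Lambda_1=TL_N\oplus T\ell$ and $\Lambda_2=TL_N\oplus Tk$. The space $\Lambda_1\cap\Lambda_0$ is the graph of a surjection $TL_N\to T\ell$, and $\Lambda_0\cap\Lambda_2=TE_y$.

In both cases
$$\Lambda_1=(\Lambda_1\cap\Lambda_0)+(\Lambda_1\cap\Lambda_2),\qquad\Lambda_0\cap\Lambda_2\subset\Lambda_1 .$$
The triple therefore splits into three symplectic summands. On the first two, $\Lambda_0$ is transverse to $\Lambda_2$ and $\Lambda_1$ equals one of them. The operator there is that of a constant strip at a transverse intersection, and has index zero. On the third summand all three subspaces equal $\Lambda_0\cap\Lambda_2$. The operator there is that of a half-plane with output at a nondegenerate minimum, and again has index zero.

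The moduli spaces that do not increase action are thus empty or a single regular point, and they contain no broken solutions. This persists under a small generic perturbation of the data. So $\alpha$ is unitriangular, and $\beta$ is unitriangular in degrees less than $d$. ∎

By (1), the module $\mathcal Q_N(-,k)$ is represented by $K_N$. The Yoneda lemma gives an $A_\infty$-functor
$$\Phi_N:\mathcal A\to\mathcal B_N,\qquad\ell\mapsto L_N,\qquad H^*\Phi_N=\alpha^{-1}\beta .$$

**Lemma 4.2.** *The functor $H^*\Phi_N$ sends continuation elements for the flow of $H_\epsilon$ to continuation elements.*

*Proof.* A continuation element is the product of the units associated with the steps of a fine generic subdivision of the isotopy. Adding these steps to the poset, we reduce to a pair $(\ell,k)$ with $k=\psi_{H_\epsilon}^{-\sigma}\ell$ and $\sigma$ small. Then $HF^0(L_N,K_N)=H^0(L_N)=\mathbb F_2$. So it suffices to show that $\beta$ does not kill the unit.

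Change $H_\epsilon$ on a compact set to a function $H'$ such that $H'|_\ell$ is Morse with a single local minimum $y$. Arrange that $y\in Y^\circ$ and $dH'(y)=0$. Replace $k$ by $k'=\psi_{H'}^{-\sigma}\ell$, which is admissible for small $\sigma$.

The unit is represented by $y$. By the preceding proof, $z_y$ has coefficient $1$ in $\beta(y)$. By (D1), the complex $\mathcal Q_N(\ell,k')$ has no generators of negative degree. Hence $[\beta(y)]\ne0$. ∎

## 5. Full faithfulness

We use the following fact from [GPS1, §3]. Let $\cdots\to A^1\to A^0$ be morphisms in a set $\mathcal C$ of degree-zero classes in an $A_\infty$-category $\mathcal O$. If $\varinjlim_iH^*\mathcal O(A^i,-)$ sends $\mathcal C$ to isomorphisms, then the natural map
$$\varinjlim_iH^*\mathcal O(A^i,-)\longrightarrow H^*\mathcal O[\mathcal C^{-1}](A^0,-)\tag{3}$$
is an isomorphism. For cofinal wrapping sequences in a Liouville manifold the hypothesis holds, and the localisation is the wrapped category on those objects.

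**Proof of Theorem A(1).** By Lemma 2.3, choose an admissible $\ell$ for each object $L$. Apply §4.2 to the branes $\ell^i=\psi_H^{i\tau}\ell$, with $H=H_{\epsilon_0}$ and $\tau$ generic, ordered by $i$. These sequences are cofinal, because $H$ is positive and homogeneous at infinity in $Y$. So $\mathcal A[\mathcal C^{-1}]$ is the full subcategory of $\mathcal W(Y)$ on the chosen branes.

The sequence $(\Phi_N)$ defines an $A_\infty$-functor $\Phi:\mathcal A\to\mathcal B$. By Lemma 4.2 it preserves continuation elements.

Fix $\ell$, $k^j$ and a degree $d$. By Lemma 3.1, the degrees of the bad intersection points of $(\ell^i,k^j)$ and $(L^i,K^j)$ tend to $+\infty$ with $i$. By Proposition 4.1,
$$\Phi:HF^d(\ell^i,k^j)\longrightarrow HF_T^d(L^i,K^j)$$
is an isomorphism for all large $i$. Therefore
$$\varinjlim_iHF^*(\ell^i,k^j)\cong\varinjlim_iHF_T^*(L^i,K^j),$$
naturally in $k^j$.

The left side sends continuation elements to isomorphisms, so the right side does too. Applying (3) to both sides shows that $\mathcal A[\mathcal C^{-1}]\to\mathcal W_T(X)$ is cohomologically fully faithful. It is surjective on objects, so it is a quasi-equivalence. Let $\Psi$ be a quasi-inverse followed by the inclusion in $\mathcal W(Y)$. ∎

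In particular, $\mathcal W_T(X)$ does not depend on the ultrafilter. If $L$ is compact, the continuation elements are the units of $H^*(L_N)$. This gives the ring isomorphism $HW^*(\ell,\ell)\cong H_T^*(L)$.

**Proof of Theorem C.** Choose numbers $0<\epsilon_j\le\epsilon_0$ with small sum, and generic $\tau_j\in[1,2]$. Let $\ell^\nu$ and $L^\nu$ be the images of $\ell$ and $L$ under the time-one flow of $\sum_{j\le\nu}\tau_jH_{\epsilon_j}$. Consecutive terms are related by the flow of $H_{\epsilon_\nu}$.

Lemma 3.1, Proposition 4.1 and Lemma 4.2 give, as above,
$$\varinjlim_\nu HF^*(\ell^\nu,k)\cong\varinjlim_\nu HF_T^*(L^\nu,K).$$

By (2), the whole isotopy moves a point of $\partial_\infty X$ by the $r$-flow for time $O(\sum\epsilon_j)$, and by rotations about those $F_i$ that lie within distance $O(\max\sqrt{\epsilon_j})$ of it. This motion is uniformly small, so the moving brane never meets $K$ at infinity. All continuation maps on the right are therefore isomorphisms, and the limit is $HF_T^*(L,K)$. ∎

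## 6. Generation

We call $X$ **$T$-Weinstein** if it has an invariant exhausting function $\phi$ with finitely many critical orbits, such that $Z$ vanishes on these orbits, $Z\phi>0$ elsewhere, and $Z\phi\ge c\operatorname{dist}^2$ near them for some $c>0$. We call such a $\phi$ a Lyapunov function.

We use the following theorem [CDGG; GPS2, Theorem 1.13]: *if the cocores of the critical handles of a Weinstein manifold are properly embedded, they generate its wrapped category.* To prove Theorem A(2), it suffices to give $Y$ a Weinstein structure whose cocores are admissible branes. The local modifications below are equivariant versions of standard ones [CE, Chapter 12].

**Step 1: making the normal directions repelling.** Critical orbits lie in $M$, since $Z\mu=\mu$. In a chart at one of them, with normal coordinate $w$, write $\lambda=\lambda_{\rm std}+dh$ with $h=O(|w|^2)$.

The Lyapunov condition survives changes of $h$ and $\phi$ whose gradients are at most a small multiple of $|w|$. So near the orbit we can replace both by their quadratic Taylor polynomials. We can then follow any path of invariant quadratic pairs satisfying the condition, by making the path parameter a slowly varying function of $\log|w|$.

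By invariance, a quadratic pair splits as a product, with a linear pair $(Z_i,\phi_i)$ on each copy of $\mathbb C^2$. The stable space of $Z_i$ is invariant and isotropic, so it has dimension $0$ or $2$.

In dimension $0$, move $Z_i$ linearly to the radial Liouville field, and then move $\phi_i$ linearly to $\frac14|\cdot|^2$.

In dimension $2$, the stable and unstable planes identify $\mathbb C^2$ with $T^*\mathbb R^2$. Up to a multiple of the generator of the action, $Z_i=-\kappa\,q\partial_q+(1+\kappa)\,\xi\partial_\xi$ with $\kappa>0$. Moving first $\phi_i$ and then $Z_i$ linearly, we reach the case $a=-|q|^2/2$ of
$$Z_a=\nabla a\cdot\partial_q+\big((1-\operatorname{Hess}a)\xi\big)\cdot\partial_\xi,\qquad\phi_a=a(q)+\tfrac14|\xi|^2 .$$

Now choose a radial function $a$ with $\operatorname{Hess}a<1$ that equals $-|q|^2/2$ for $|q|\ge1$ and equals $|q|^2/4+\mathrm{const}$ near $0$. Arrange that its only other critical points form a nondegenerate circle. Then $\phi_a$ is Lyapunov for $Z_a$, and the pair is radial near the origin.

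Insert $\epsilon^2a(q/\epsilon)$ in each such factor, multiplying the changes in $h$ and $\phi$ by a fixed invariant cutoff. Where the cutoff varies, $d\phi$ changes by $O(\epsilon)$. There the Liouville field is, up to $O(\epsilon)$, a convex combination of the old and new product fields. Both fields are uniformly bounded and increase the old $\phi$ at a rate at least $c|w|^2-O(\epsilon)$. So the Lyapunov condition holds for small $\epsilon$.

Near every critical orbit, $(\lambda,\phi)$ is now the product of a pair on $T^*T'\times V$ with copies of $(\mathbb C^2,\lambda_{\rm std},\frac14|\cdot|^2)$. We may assume that the critical values are distinct.

**Step 2: symmetrising.** Construct the $R_i$ and symmetrise $\lambda$ as in Proposition 2.2, using product metrics in these charts. The form is unchanged near the critical orbits, and the change elsewhere is $C^0$-small. So $\phi$ remains Lyapunov.

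On $W$, the zeros of $Z$ form finitely many tori $C=\{v=0,\ p=0\}$. Near each of them,
$$\lambda_+=\lambda_V+\sum p_i\,d\theta_i,\qquad\phi=\phi_V+\sum p_i, \tag{4}$$
where the Liouville field $Z_V$ of $\lambda_V$ has a hyperbolic zero at the origin.

Call $C$ *maximal* if the local unstable manifold $\Delta_V$ of $Z_V$ is Lagrangian. In that case let $\Delta_C\subset W$ be the forward orbit of $\Delta_V\times\{\theta=0\}$. It is transverse to the strata and injects into $M/T$. Indeed both properties hold near $C$, and the flow preserves the strata and covers a flow on $M/T$.

**Step 3: general position.** We arrange that no $\Delta_C$ meets the stable manifold of another critical torus $C'$. Treat the tori $C'$ in increasing order of $\phi$.

In the chart (4) at $C'$, the stable manifold lies in $\{p=0\}$ and is the preimage of that of $Z_V$. Take a level set of $\phi_V$ just below the critical value. It is a contact manifold, which the stable manifold of $Z_V$ meets in a compact isotropic sphere. The projections of the sets $\Delta_C\cap\{p=0\}$ meet it in immersed Legendrians. By Sard's theorem, a small contact isotopy moves the sphere off these Legendrians.

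Lift this isotopy to a Hamiltonian one, cut it off in a thin slab above the level, and use it to pull back $\lambda_V$. This realises the motion of the sphere and changes $\lambda_V$ by $dh$, with $h$ small and supported in the slab. Multiplying $h$ by a cutoff in $(\zeta,p)$ realises the change on $X$, invariantly and symmetrically. Trajectories converging to lower critical tori are unaffected.

**Step 4: admissible planes.** Construct $W_\epsilon$ and $Y$, extending $\lambda_+$ by the formula (4) near the critical tori. For maximal $C$, let $\ell_C\subset Y$ be the forward orbit of $\Delta_V\times\{\theta=0\}$, now allowing negative $p_i$.

Every nonconstant trajectory in $\ell_C$ escapes to infinity. Inside $Y_+$ this follows from Step 3, and outside it follows from $Zp_i=p_i$. Hence $\ell_C$ is a properly embedded Lagrangian plane on which $\lambda$ vanishes. By Step 2 it is admissible.

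**Step 5: the planes are cocores.** Extend $\phi$ smoothly to $W_\epsilon$, using (4) near the critical tori. For small $\epsilon$, the function $Z\phi$ has a positive lower bound away from fixed neighbourhoods of these tori.

Choose a function $b$ on $[-\epsilon,\infty)$ with $|b'|\le1$ and $b(p)=p$ for $p\ge\epsilon$, whose only critical point is a nondegenerate minimum at $0$. Near each torus, add to $\phi$ a fixed cutoff times $\sum(b(p_i)-p_i)$. Where the cutoff varies, this changes $Z\phi$ by $O(\epsilon)$. The result is a Morse–Bott Lyapunov function on $W_\epsilon$.

Near each critical torus $C$, take a cutoff $\chi$ with very small support. We require that the support misses the other planes $\ell_{C'}$ and, if $C$ is maximal, meets $\ell_C$ only in $\{\theta=0\}$. For small $\sigma>0$, add
$$\sigma\,d\Big(\chi\sum p_i\sin\theta_i\Big)\ \text{ to }\lambda,\qquad\sigma\chi\sum\cos\theta_i\ \text{ to }\phi .$$
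Near $C$ the Liouville field becomes
$$Z_V+\sum\big((1+\sigma\cos\theta_i)\,p_i\partial_{p_i}-\sigma\sin\theta_i\,\partial_{\theta_i}\big),$$
and the new $\phi$ is a Morse Lyapunov function for it. Extend $\phi$ to an exhausting Lyapunov function by interpolating with a steep function of $r$ near the boundary.

We now have a Weinstein structure on $Y$. Its form differs from the original one by the differential of a compactly supported function, so the wrapped category is unchanged. Its zeros of middle index are exactly the points $\theta=0$ on the maximal tori. The new form still vanishes on each $\ell_C$, so these planes are the cocores.

They generate $\mathcal W(Y)$, and $\Psi(\Gamma\circ\ell_C)\cong\ell_C$. This proves Theorem A(2). ∎

## 7. The affine case

**Proof of Corollary B.** Embed $B$ in an affine space with coordinate $w$, and embed each $\mathcal L_i$ as a subbundle of a trivial bundle. Give $X$ the form $\lambda=d^c\phi=-d\phi\circ J$, where
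$$\phi=|w|^2+\sum(\|x_i\|^2+\|y_i\|^2).$$
Then $M=\{\|x_i\|=\|y_i\|\}$ and $M/T=B$. The action is nodal, because $D$ has normal crossings. After a small invariant perturbation of $\phi$ making its critical orbits nondegenerate [Wa], $X$ is $T$-Weinstein.

The relative volume form $\bigwedge dx_i/x_i$ turns the grading of $B$ into an invariant grading of $X$, which reduces to the restricted grading of $B\setminus D$. By Theorem A, it remains to identify $Y$ with the affine variety $B\setminus D$.

Put $\phi_0=|w|^2+2\sum\|f_i\|$. The difference $\phi-\phi_0=\sum(\|x_i\|-\|y_i\|)^2$ vanishes to second order on $M^\circ$. So the reduced form is $d^c\phi_0$.

The compatibility argument in Lemma 2.1 applies to any smooth equivariant chart in which $M$ has the standard equations, and in particular to charts built from the algebraic coordinates $x_i,y_i$. So $Y_+$ is the real oriented blow-up of $B$ along $D$.

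Give $\mathcal L_i^{\otimes2}$ a second metric $\|\cdot\|'$ by writing it as a quotient of a trivial bundle. The form $\eta=d^c\sum\log\|f_i\|'$ is locally $\sum d\arg f_i$ plus a smooth form on $B$, so it is angular. Moreover
$$\lambda_+-\epsilon\eta=d^c\phi_\epsilon,\qquad\phi_\epsilon=\phi_0-\epsilon\sum\log\|f_i\|',$$
and $\phi_\epsilon$ is exhausting and strictly plurisubharmonic on $B\setminus D$ for $\epsilon>0$.

These functions are definable in the o-minimal structure $\mathbb R_{\exp}$ [DM]. If two definable functions tend to $+\infty$ along a definable curve, both eventually have positive derivative along it. No convex combination of them can then be critical at points far along the curve.

Apply this observation, with curve selection, to $\phi_\epsilon=(1-\epsilon)\phi_0+\epsilon\phi_1$. It shows that the critical points of all $\phi_\epsilon$ with $0<\epsilon\le1$ lie in one set $\{\phi_0<c\}$. Take $W=\{\phi_0\le c\}\subset Y_+$ and $\epsilon$ small. The Liouville field points out of $W$, so $W$ contains the whole skeleton of $d^c\phi_\epsilon$. Thus $Y$ is the Liouville completion associated with $\phi_\epsilon$.

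The same observation applies to the segment joining $\phi_\epsilon$ to the squared norm of a closed affine embedding of $B\setminus D$. Its critical points stay in a compact set, so it gives a Liouville homotopy. Hence $Y$ is the standard Liouville manifold of $B\setminus D$. ∎

For example, take $B=\mathbb C$ and $f=1-w^2$. Corollary B identifies $\operatorname{Tw}\mathcal W_{S^1}(T^*S^2)$ with the twisted complexes over the wrapped category of the pair of pants. This is the example that motivated [LS].
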